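\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Iw}{\mathbf I}
\newcommand{\Zst}{\mathfrak Z^{\rm st}}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\Bun}{Bun}
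\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{On cyclic base change and the stable Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fargues--Scholze parametrization is compatible with base change, in the sense of character identities, for every quasi-split group over a $p$-adic field and every cyclic extension of that field. Equivalently, base change of stable orbital integrals commutes with the stable Bernstein center. There is no restriction on $p$ or on the ramification of the extension. The proof compares two Hitchin fibrations on the Fargues--Fontaine curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ with Weil group $W_F$, and let $G$ be a quasi-split connected reductive group over $F$. Fargues and Scholze attach to each irreducible smooth complex representation $\pi$ of $G(F)$ a semisimple parameter $\varphi_\pi: W_F \to {}^LG$ (see \cite{FS}, and \cite{S25} for its independence of $\ell$). The stable Bernstein center $\Zst(G/F)$ of \cite{H14} is the ring of regular functions on the variety of semisimple parameters. Through $\pi \mapsto \varphi_\pi$ it maps to the Bernstein center, and so acts on $C_c^\infty(G(F))$ by convolution.

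Let $E/F$ be a cyclic extension and let $\theta$ generate its Galois group. For parameters, base change is restriction to $W_E$, and it gives a homomorphism
$$
b: \Zst(G/E) \longrightarrow \Zst(G/F), \qquad b(Z)(\varphi) = Z(\varphi|_{W_E}).
$$
In harmonic analysis, base change is defined by the norm map $\mathcal N$ from $\theta$-conjugacy classes in $G(E)$ to stable classes in $G(F)$. Functions $\phi \in C_c^\infty(G(E))$ and $f \in C_c^\infty(G(F))$ are called {\em associated} if their stable orbital integrals correspond under $\mathcal N$ (see \S\ref{notation_sec}). We will show that these two notions of base change agree.

\begin{theorem} \label{main_thm}
For every $G$ and $E/F$ as above, the following hold.
\begin{enumerate}
\item[(A)] If $\phi$ and $f$ are associated, then so are $Z * \phi$ and $b(Z) * f$, for all $Z \in \Zst(G/E)$.
\item[(B)] Let $\Theta$ be a stable linear combination of characters of irreducible tempered representations of $G(F)$, all with parameter $\varphi$. Then $\Theta \circ \mathcal N$ is a linear combination of twisted characters of $\theta$-stable irreducible tempered representations $\Pi$ of $G(E)$, all with $\varphi_\Pi = \varphi|_{W_E}$.
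\item[(C)] Let $L/F$ be any finite Galois extension. For every irreducible representation $\pi$ of $G(F)$ there is an irreducible representation $\Pi$ of $G(L)$ with $\varphi_\Pi = \varphi_\pi|_{W_L}$.
\end{enumerate}
\end{theorem}

In (B), the existence of an expansion in twisted characters is due to M{\oe}glin and Waldspurger \cite{MW}. Our contribution is the identification of the parameters.

The proof uses the following analogue of Tsen's theorem. Fargues has conjectured that the function field of the Fargues--Fontaine curve is even $C_1$ \cite{Fa}; see \cite{Ba} for earlier results on its cohomology.

\begin{theorem} \label{tsen_thm}
Every complete algebraically closed nonarchimedean field over $\overline{\mathbb F}_p$ is contained in another such field $C$ for which the function field of the curve $X_C$ has cohomological dimension at most $1$.
\end{theorem}

Theorem \ref{main_thm} is proved as follows. The action of $\Zst(G/F)$ on orbital integrals can be read off from the monodromy of the cohomology of a stack of multiplicative Higgs bundles, that is, of $G$-bundles on the curve with a meromorphic automorphism. Twisted orbital integrals on $G(E)$ lead to a second stack, in which the automorphism is $\theta$-semilinear. Both stacks map to one Hitchin base $\cB$. They are not isomorphic, even locally on $\cB$. Theorem \ref{tsen_thm} shows, however, that they become locally isomorphic once we allow orbifold structure at a few auxiliary points. They then differ by a torsor of {\em finite order} under a Picard stack $\cP^0$.

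The affine Springer action at the auxiliary points lets us form a ``stable quotient'' of the cohomology of each fibration, and we prove that $\cP^0$ acts {\em unipotently} on it. A twist of finite order cannot change a unipotent object. So the two stable quotients are canonically isomorphic, and in particular they have the same monodromy.

We now describe what was known before. Haines \cite{H15} constructed Satake parameters for representations with parahoric fixed vectors and conjectured that they compute Langlands parameters. Q.~Li \cite{LiQ} proved this for $\varphi_\pi$, which makes the action of $\Zst$ on parahoric Hecke algebras explicit. For unramified $E/F$, statement (A) is the base change conjecture of \cite[\S6]{H14}, with $\pi \mapsto \varphi_\pi$ replacing the hypothetical correspondence used there. It was suggested by the fundamental lemmas of Clozel and Labesse \cite{Cl, La90} and of Haines \cite{H09, H12}, which S.~Li \cite{LiS} has extended to all principal series blocks of unramified groups. For ${\rm GL}_n$ the theorem follows from \cite{AC}, the local Langlands correspondence, and \cite[IX.7.4]{FS}. For general groups, Feng \cite{Fe} proved a form of base change modulo $\ell$ for extensions of prime degree $\ell \neq p$, using Tate cohomology in place of characters; see \cite{CF} for applications. Our main concern is with ramified extensions, the wild ones included. We do not treat inner forms or local fields of positive characteristic.

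Several ideas in the proof are borrowed. Multiplicative Higgs bundles were attached to trace formulas by Frenkel and Ng\^o \cite{FN}. The Picard stack and the homotopy argument come from \cite{Ngo}, and twists of Hitchin fibrations by gerbes are used in \cite{GWZ}. The Springer action is Lusztig's \cite{Lu}, in the form developed in \cite{Y11, BKV}, and its link with the Picard action is due to Yun \cite{Y14}. That Hecke operators detect stability is the theme of \cite{HKW, Han}.

The article is organized as follows. After fixing notation in \S\ref{notation_sec}, we prove Theorem \ref{tsen_thm} in \S\ref{tsen_sec}. In \S\ref{exc_sec} we express excursion operators in terms of Higgs bundles, and in \S\ref{hitchin_sec} we show that the two fibrations are locally isomorphic. The stable quotient is constructed in \S\ref{springer_sec}, and unipotence is proved in \S\ref{unip_sec}. The comparison is made modulo a large prime $\ell$ in \S\ref{comp_sec}. We deduce Theorem \ref{main_thm} in \S\ref{proof_sec}.

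\section{Notation and conventions} \label{notation_sec}

Put $r = [E:F]$. Let $W$ be the absolute Weyl group of $G$, and let $\chi: G \to \fc = G/\!/G$ be the adjoint quotient. A strongly regular $a \in \fc(F)$ determines an $F$-torus $T_a$, the centralizer of any element above it. We call $a$ {\em elliptic} if it is strongly regular and $T_a/Z(G)$ is anisotropic.

For $\delta \in G(E)$ set $N\delta = \delta\,\theta(\delta) \cdots \theta^{r-1}(\delta)$. Then $\chi(N\delta) \in \fc(F)$. If this point is strongly regular, it defines a stable class $\mathcal N\delta$ in $G(F)$ \cite{Ko}. For strongly regular $a$ put
$$
\SO_a(f) = \sum_{\chi(\gamma) = a} \int_{T_a(F) \backslash G(F)} f(x^{-1}\gamma x)\,dx, \quad
\SO^\theta_a(\phi) = \sum_{\chi(N\delta) = a} \int_{T_a(F) \backslash G(E)} \phi(x^{-1}\delta\,\theta x)\,dx.
$$
The sums run over conjugacy classes and $\theta$-conjugacy classes respectively. The functions $\phi$ and $f$ are associated if $\SO^\theta_a(\phi) = \SO_a(f)$ for all such $a$. We use Haar measures for which open pro-$p$ subgroups have volume in $p^{\Z}$. These definitions then make sense over any $\Z[1/p]$-algebra.

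In \S\S\ref{exc_sec}--\ref{comp_sec} {\em we assume that $G_{\rm der}$ is simply connected}. The regular centralizer is then a smooth commutative affine group scheme $J \to \fc$ (\cite[2.1.1]{Ngo}; for groups see \cite[\S2]{Chi}). If $\cE$ is a $G$-bundle with an automorphism $g$, and $a = \chi(g)$, then $J_a := a^*J$ acts functorially on $(\cE, g)$. There is a section $\tau$ of $J$ which acts as $g$. Let $J^\circ$ be the fiberwise neutral component. We fix $m \geq 2$ with $\tau^m \in J^\circ$ and put $n = mr$. Over an algebraically closed field we have:
\begin{enumerate}
\item[(J)] If $g$ lies in a Borel subgroup $B$, then $J_{\chi(g)}$ maps into $B$. The maximal torus of $J_{\chi(g)}$ maps into the center of the centralizer $G_{g_s}$ of the semisimple part of $g$.
\end{enumerate}
The first assertion follows from the density of regular semisimple elements in $B$. The second follows from the density of regular elements in the unipotent variety of $G_{g_s}$.

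We follow \cite{FS} for $X_S$, $\Div^1_F$ and $\Bun_G$. The curve for $E$ is $X_S \otimes_F E$. The letter $C$ always denotes a field as in the hypothesis of Theorem \ref{tsen_thm}, and $K_C$ is the function field of the algebraic curve $X_C$. The closed points of $X_C$ have algebraically closed residue fields of characteristic $0$.

From \S\ref{exc_sec} on, sheaves have coefficients in $\Lambda = \overline{\mathbb F}_\ell$, with a chosen $\sqrt p$. Here $\ell > |W|$, and $\ell$ is prime to $p$, to $n$, and to the degree of the splitting field of $G$. Direct images with compact support for stacks are those of \cite{GHW, HM}. Our stacks are partially proper and our sheaves are overconvergent (cf.~\cite[\S2]{S25}). Hence maps of sheaves can be tested at geometric points of rank one, whose residue fields we may enlarge. Two further facts will be used repeatedly.
\begin{enumerate}
\item[(H)] On a connected v-stack, every map between constant sheaves is constant. Thus an operator on cohomology which moves in a connected family does not depend on the parameter.
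\item[(P)] A connected cohomologically smooth diamond stays connected when one removes a locally finite union of closed smooth subspaces of codimension one. This follows from purity.
\end{enumerate}

\section{The function field of the curve} \label{tsen_sec}

The following lemma imitates the classical use of the Borsuk--Ulam theorem to solve real forms of odd degree.

\begin{lemma} \label{BU_lem}
Suppose $F$ contains $\mu_l$ for a prime $l \nmid p\rho$. Then any $k$ forms of degree $\rho$ in $N > k\rho$ variables over $K_C$ have a nontrivial common zero over $K_{C'}$, for some $C' \supset C$.
\end{lemma}

\begin{proof}
After clearing denominators, the coefficients lie in $H^0(X_C, \cO(c))$ for some $c \geq 0$. For $d > 0$ the forms define a map of Banach--Colmez spaces
$$
A = \mathcal{BC}(\cO(d))^N \longrightarrow A' = \mathcal{BC}(\cO(\rho d + c))^k.
$$
These spaces are cohomologically smooth of dimensions $s = Nd$ and $s' = k(\rho d + c)$. Their $\mathbb F_l$-cohomology, with or without supports, is that of affine spaces of the same dimensions \cite[II.2.5, V.2.1]{FS}. Choose $d$ so that $s > s'$.

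If there is no nontrivial zero over any $C'$, we obtain a map $A \smallsetminus 0 \to A' \smallsetminus 0$. The group $\mu_l$ acts freely on both sides, and the map is equivariant for its automorphism $\zeta \mapsto \zeta^\rho$. By excision and duality, $A \smallsetminus 0$ has the cohomology of a sphere of dimension $2s-1$. So the nonzero group $H^{2s-1}(\mu_l, \mathbb F_l)$ injects into the cohomology of $(A \smallsetminus 0)/\mu_l$. This injection factors through $H^{2s-1}((A' \smallsetminus 0)/\mu_l, \mathbb F_l)$, which vanishes by Poincar\'e duality since $2s - 1 > 2s'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsen_thm}]
Starting from the given field, choose a chain $(C_\alpha)_{\alpha < \omega_1}$ with the following property: each finite system of forms over $K_{C_\alpha}$ which has a nontrivial zero over some $K_{C'}$ has one over $K_{C_{\alpha+1}}$. The union $C$ is complete and algebraically closed. A section of $\cO(d)$ involves only countably many elements of $C$, so $K_C = \bigcup K_{C_\alpha}$. Hence Lemma \ref{BU_lem} holds for this $C$ with $C' = C$. By restriction of scalars, the same is true with $F$ replaced by a finite extension.

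It suffices to show that ${\rm Br}(K')$ has no $\rho$-torsion, for every finite extension $K'/K_C$ and every prime $\rho$. Let $q$ be the order of the residue field of $F$, and choose a prime $c > \rho$. The integer $(q^c - 1)/(q-1)$ is prime to $p\rho$; let $l$ be a prime factor of it. The unramified extension $F_1/F$ of degree $c$ contains $\mu_l$.

Suppose some factor of $K' \otimes_F F_1$ had a central division algebra of degree $\rho^i > 1$. Its reduced norm would be an anisotropic form of degree $\rho^i$ in $\rho^{2i}$ variables. Restricting scalars to $K_C \otimes_F F_1$ would contradict the lemma. Thus ${\rm Br}(K' \otimes_F F_1)$ has no $\rho$-torsion. As $c \neq \rho$, corestriction gives the same for ${\rm Br}(K')$.
\end{proof}

We call $C$ {\em large} if $K_C$ has cohomological dimension at most $1$.

\begin{cor} \label{tsen_cor}
Let $C$ be large, and let $H$ be a connected commutative linear group over $K = K_C$. Then $H^1(K,H) = 0$, and the norm $H(K') \to H(K)$ is surjective for every cyclic extension $K'/K$. Moreover $H(K)$ is dense in $\prod_{v \in \Sigma} H(K_v)$ for every finite set $\Sigma$ of closed points.
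\end{cor}

\begin{proof}
We may assume $H$ is a torus. Its $H^1$ and $H^2$ vanish over $K$ and over $K'$, which gives the first two assertions. Write $H$ as the quotient of an induced torus $H'$ by a torus. Then $H'(K_v) \to H(K_v)$ is surjective, because $K_v$ has cohomological dimension $1$. Weak approximation for $H'$ gives the last assertion.
\end{proof}

We fix a large field $C_0 \supset \Cp^\flat$ and write $X = X_{C_0}$.

\begin{lemma} \label{cover_lem}
There is a finite cover of regular curves $X' \to X$, cyclic of degree $n = mr$ with generator $\vartheta$, such that $X'/\langle \vartheta^r \rangle = X \otimes_F E$ with $\vartheta$ inducing $\theta$, and such that $X' \to X \otimes_F E$ is totally ramified at some point.
\end{lemma}

\begin{proof}
Put $K = K_{C_0}$. Since $H^2(K, \Z/m) = 0$, the class of $(E, \theta)$ in $H^1(K, \Z/r)$ lifts to a class $\eta \in H^1(K, \Z/n)$. Choose a point $z$ at which $\eta$ is unramified. It splits completely in $K(\mu_m)$. Take a function in $K(\mu_m)$ with valuation $1$ at one place above $z$ and $0$ at the others. The corestriction of its Kummer class is an element of $H^1(K, \Z/m)$ which is totally ramified at $z$. Adding this element to $\eta$ gives the required cover.
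\end{proof}

\section{Review of excursion operators} \label{exc_sec}

Let $I$ be a finite set and let $V$ be a representation of $({}^LG)^I$ over $\Lambda$. Denote by $\cS_V$ its Satake sheaf on the local Hecke stack, and also any pullback of that sheaf.

Let $\cM^F \to (\Div^1_F)^I$ classify a $G$-bundle $\cE$ on $X_S$ together with a modification $g: \cE \dashrightarrow \cE$ at the legs. Let $\cM^E \to (\Div^1_E)^I$ classify a $G$-bundle $\cE$ on $X_S \otimes_F E$ together with a modification $\delta: \theta^*\cE \dashrightarrow \cE$ at the legs. We regard $\delta$ as a $\theta$-semilinear map. For $? \in \{F, E\}$, let $\cH^{q,?}_V$ be the $q$-th direct image with compact support of $\cS_V$ from $\cM^?$ to $(\Div^1_?)^I$. For $V = 1$ the legs play no role, and we write $H^?$ for the stalk of $\cH^{0,?}_1$.

An {\em excursion datum} consists of $I$ and $V$, two maps $\alpha: 1 \to V$ and $\beta: V \to 1$ which are equivariant for the diagonal $\widehat G$, and an element $\gamma \in W_E^I$. It defines the function $Z(\varphi) = \beta \circ \varphi(\gamma) \circ \alpha$ on parameters of $W_E$. The same formula, applied to parameters of $W_F$, defines $b(Z)$. We use the same symbols for the corresponding elements of the Bernstein centers. Over $\mathbb C$, functions of this form separate the semisimple parameters of $W_E$ \cite[VIII.3]{FS}.

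If $\mathcal Y$ is a disjoint union of classifying stacks of $T_a(F)$, then $H^q_c(\mathcal Y) = 0$ for $q > 0$. The Haar measure identifies $H^0_c(\mathcal Y)$ with $\Lambda[\pi_0 \mathcal Y]$. We write $\int: H^0_c(\mathcal Y) \to \Lambda$ for the sum of the coefficients.

\begin{prop} \label{exc_prop}
\begin{enumerate}
\item[(a)] The sheaves $\cH^{q,?}_V$ become constant on $(\Spd \Cp)^I$. Hence $W_?^I$ acts on their stalks, and $\beta \circ \gamma \circ \alpha$ is an endomorphism of $H^?$.
\item[(b)] Locally constant, compactly supported $\Lambda$-valued functions $f$ on $G(F)$ and $\phi$ on $G(E)$ define classes $[f] \in H^F$ and $[\phi] \in H^E$. The endomorphism in \textup{(a)} sends them to $[b(Z) * f]$ and $[Z * \phi]$.
\item[(c)] Let $a \in \fc(F)$. The restriction of $[f]$ to the locus $\chi(g) = a$ depends only on $f|_{\chi^{-1}(a)}$. For strongly regular $a$, its integral is $\SO_a(f)$. The same holds for $[\phi]$, the locus $\chi(\delta^r) = a$, and $\SO^\theta_a(\phi)$.
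\end{enumerate}
\end{prop}

\begin{proof}
Push $\cS_V$ forward from the global Hecke stack to $\Bun_G \times \Bun_G \times (\Div^1)^I$. The resulting kernel is obtained by applying a Hecke operator for $G \times G$ to $\Delta_!\Lambda$. It therefore descends to $\Bun_G \times \Bun_G \times [*/W_?^I]$ by \cite[IX.2.3]{FS}. By base change, $\cH_V^{q,?}$ is computed by restricting the kernel to the diagonal, or to the graph of $\theta$, and taking cohomology with compact support along $\Bun_G$. This proves (a).

On the square of the open stratum $[*/G(F)]$, the kernel $\Delta_!\Lambda$ is the regular representation on $C_c^\infty(G(F), \Lambda)$. By definition, an excursion operator acts on it through its image in the Bernstein center. For a unimodular locally pro-$p$ group, a Haar measure identifies $R\Gamma_c$ of the classifying stack with derived coinvariants (cf.~\cite[\S4]{HKW}). So $f$ defines a class on the open substack $[G(F)/G(F)]$, and $[f]$ is its extension by zero. The twisted case is the same, and (b) follows. Restriction to a fiber corresponds to restriction of functions. On an orbit, passage to coinvariants is integration against the quotient measure. This gives (c).
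\end{proof}

\section{The twisted Hitchin fibrations} \label{hitchin_sec}

We now work over $\Spd C_0$ and fix a cover $X'$ as in Lemma \ref{cover_lem}. Let $z_1, \dots, z_t$ be its branch points, and let $z_0$ be one more closed point of $X$. Choose $z'_i \in X'$ above $z_i$. Its inertia group $\mu_i$ is contained in $\langle \vartheta^r \rangle$, and $\mu_0$ is trivial. The cover defines a finite locally free algebra $\cA$ on each $X_S$. By a bundle on $X'_S$ we mean a bundle over $\cA$.

Let $U$ classify legs $(x_j) \in (\Div^1_F)^I$ whose sum $D$ avoids the $z_i$, together with a section $\sigma$ of $X'_S \to X_S$ over $D$. Such a section extends uniquely to a germ of neighborhood of $D$. There is an evident map $U \to (\Div^1_E)^I$. Put
$$
\widetilde U = U \times_{(\Div^1_E)^I} (\Spd \Cp)^I.
$$

\begin{lemma} \label{conn_lem}
The space $\widetilde U$ is connected.
\end{lemma}

\begin{proof}
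A torsor under a profinite group is connected if all its finite quotients are. We may therefore replace $\Cp$ by $\breve L$, for $L/E$ finite Galois. Now $\Spd \breve L \times \Spd C_0$ is the diamond of the connected curve $Y_{C_0, L}$. Remove the points above the $z_i$. Let $Y'$ be the pullback to what remains of the $\Z/m$-cover $X' \to X \otimes_F E$.

Our space is obtained from $(Y')^I$ by removing the smooth divisors on which two legs meet in $X$ but not in $X'$. By (P) it suffices to show that $Y'$ is geometrically connected. For this it suffices that no quotient cover of prime degree $l$ is split, even after enlarging $C_0$.

Choose a point above the totally ramified point, with equation $y = \pi_L - [\varpi]$. Near it, the quotient cover is obtained by extracting an $l$-th root of $y$. Consider a small circle $|y| = |[c]|$, with $|c| < |\varpi|$, and put $T = y/[c]$. The circle has as ring of definition the $[\varpi]$-adic completion $A$ of
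$$
W_{\cO_L}(\cO_{C_0})[T^{\pm 1}]/(\pi_L - [\varpi] - [c]T).
$$
We have $A/[\varpi] = (\cO_{C_0}/\varpi)[T^{\pm 1}]$. So each nonzero function on the circle is a Teichm\"uller element times an element of $A$ with nonzero image in $k[T^{\pm 1}]$, where $k$ is the residue field of $C_0$. Since $T$ is not an $l$-th power in $k[T^{\pm 1}]$, the function $y$ has no $l$-th root on the circle.
\end{proof}

\begin{defn}
For $k \in \Z$, let $\cM^k \to U$ classify the following data:
\begin{itemize}
\item a $G$-bundle $\cE$ on the part of $X'_S$ above $X_S \smallsetminus D$;
\item an automorphism $g$ of $\cE$ and a $\vartheta$-semilinear automorphism $\delta$ of $\cE$, which commute and satisfy $\delta^n = g^{mk}$;
\item an extension of $\sigma^*\cE$ across $D$, along which $g$ is meromorphic.
\end{itemize}
\end{defn}

The last datum gives a map to the local Hecke stack. We always replace $\cM^k$ by the preimage of a bounded closed substack containing the supports of $\cS_V$ and $\cS_1$.

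The element $\epsilon = \delta^r g^{-k}$ satisfies $\epsilon^m = 1$, so it makes $\cE$ equivariant under $\langle \vartheta^r \rangle$. Consider the open and closed substack of $\cM^k$ on which each $\mu_i$ acts trivially on the fiber at $z'_i$. There $\cE$ descends to $X_S \otimes_F E$, and after descent $\delta^r = g^k$.
\begin{itemize}
\item For $k = 0$, the map $\delta$ is a descent datum to $X_S$. The substack is $\cM^F|_U$.
\item For $k = 1$, use $\delta, \dots, \delta^{r-1}$ to transport the extension across $\sigma(D)$ to the other sheets. Then $\delta$ is a modification only along $\sigma(D)$, where it has the same relative position as $g$. The substack is $\cM^E|_U$.
\end{itemize}
These identifications respect the Satake sheaves, because the formal neighborhoods of the legs in the two curves are the same (cf.~\cite[IX.6.3]{FS}).

The invariant $a = \chi(g)$ is fixed by $\vartheta$, so it is a map $X_S \smallsetminus D \to \fc$ with poles of bounded order. Let $\pr: \cB \to U$ be the space of such maps. It is closed in a relative Banach--Colmez space, so $\pr_!$ has finite cohomological dimension. We obtain Hitchin maps
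$$
h: \cM^k \longrightarrow \cB.
$$
The functor $h_!$ is defined: forgetting $g$ and $\delta$ exhibits $\cM^k$ as a partially proper relative locally spatial diamond, locally of finite dimension, over a stack of parahoric bundles on $X_S \otimes_F E$.

\begin{defn}
Let $\cP^k \to \cB$ be the v-stack associated with the following data:
\begin{itemize}
\item a $J_a^\circ$-torsor, for the analytic topology, on the part of $X'_S$ above $X_S \smallsetminus D$, with a $\vartheta$-semilinear automorphism $\delta$ such that $\delta^n = \tau^{mk}$;
\item a germ of trivialization of its pullback by $\sigma$ on a punctured neighborhood of $D$;
\item for each $i$, a trivialization on the formal neighborhood of $z'_i$, on which $\mu_i$ acts by a homomorphism $\kappa_i: \mu_i \to J_a$. Here $\mu_i$ acts on the induced $J_a$-torsor through $\epsilon = \delta^r \tau^{-k}$.
\end{itemize}
\end{defn}

Contracted product makes $\coprod_k \cP^k$ a Picard stack over $\cB$. Twisting gives an action $\cP^k \times_{\cB} \cM^{k'} \to \cM^{k+k'}$. Because of the trivialization near $D$, the map to the local Hecke stack is invariant under this action.

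The trivial torsor with $\delta = \tau^m\vartheta$ is a global section of $\cP^n$. It acts by $\delta \mapsto \delta g^m$, leaving $\epsilon$ unchanged. Dividing by it, we regard $k$ as an element of $\Z/n$ from now on, and we put
$$
\cP = \coprod_{k \in \Z/n} \cP^k, \qquad \cM = \coprod_{k \in \Z/n} \cM^k.
$$

\begin{prop} \label{local_prop}
The map $\cP^1 \to \cB$ is surjective for the v-topology.
\end{prop}

\begin{proof}
Let $S \to \cB$ be affinoid perfectoid and let $s \in S$. Choose $S_\infty = \Spa(C, C^+) \to S$, with $C$ large, sending the closed point to $s$. There is a tautological map from $S_\infty$ to the perfectoid polydisc over $S$ with coordinates indexed by $C^+$. It identifies $S_\infty$ with the limit of the rational neighborhoods $S_\alpha$ of a point. The maps $S_\alpha \to S$ are open. So it suffices to show that $\cP^1(S_\alpha)$ is nonempty for some $\alpha$.

Call a section $j$ of $J_a^\circ(\cA)$ over an open subset of the curve a {\em solution} if its norm is $\tau^m$. Then $j\vartheta$ is a semilinear automorphism of the trivial torsor, with $n$-th power $\tau^m$. An isomorphism between solutions $j$ and $j'$ is a section $u$ with $j/j' = \vartheta(u)/u$.

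We first work over $S_\infty$. By Corollary \ref{tsen_cor} there is a solution $j$ outside a finite set $\Sigma$ of closed points. We enlarge $\Sigma$ to contain $D$ and the $z_i$. Near each $v \in \Sigma$ there is a second solution $j_v$:
\begin{itemize}
\item If $v \in D$, the cover splits near $v$. On the complement of $D$, take $\tau^m$ on the sheet $\sigma$ and $1$ on the other sheets.
\item If $v \notin D$, take an $n$-th root of $\tau^m$ in $J^\circ_a$ over the henselian local ring of $X_C$ at $v$. It exists because the $n$-th power map of $J^\circ$ is \'etale and surjective.
\end{itemize}
The fraction field of the henselian local ring has cohomological dimension $1$. So $j$ and $j_v$ are isomorphic over it, and hence on a punctured analytic neighborhood of $v$.

Write the curve as the union of two closed annuli which meet in two circles missing $\Sigma$. Choose small disjoint closed discs $\Delta_v$ around the points of $\Sigma$, also missing these circles. Let $Y_1$ and $Y_2$ be obtained from the annuli by removing smaller open discs. Then $Y_1$, $Y_2$ and the $\Delta_v$ form an affinoid cover, with affinoid overlaps and no triple overlaps. For large $\alpha$ it comes from a cover of $X_{S_\alpha}$ with the same properties, in which $D$ and the $z_i$ meet only the corresponding discs. The $j_v$ also descend to $S_\alpha$, since they are defined by sections of \'etale maps.

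Solutions on $Y_1$ or $Y_2$, and isomorphisms on overlaps, are sections of smooth quasi-affine schemes. The ring of functions on each of our affinoids is the completed colimit of the corresponding rings over the $S_\alpha$. By henselian approximation \cite[5.4.21]{GR}, the sections defined over some $S_\alpha$ are dense among those over $S_\infty$.

Approximate $j$ in this way on $Y_1$ and on $Y_2$. On these sets $u \mapsto \vartheta(u)/u$ is a smooth map onto the kernel of the norm, so sufficiently close solutions are isomorphic. Thus on each overlap the two chosen solutions are isomorphic over $S_\infty$. By density they are isomorphic over some $S_\alpha$. There is no cocycle condition, so they glue. The tautological trivializations on the $\Delta_v$ supply the remaining data.
\end{proof}

\section{Construction of the stable quotient} \label{springer_sec}

Fix one of the points $z = z_i$, and write $\mu = \mu_i$ and $e = |\mu|$. Let $O \subset O' = O[\varpi']$ be the completed local rings at $z$ and $z'$, where $\varpi'^e$ is a uniformizer of $O$. An embedding $\overline F \to O$ splits $G$. Let $T$ be a split maximal torus, with cocharacter lattice $X_*$. Let
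$$
\tW = X_* \rtimes W = W_{\rm aff} \rtimes \Omega
$$
be the Iwahori--Weyl group over $O'[1/\varpi']$. For a standard parahoric $P \supset \Iw$, write $L_P$ for its reductive quotient and $W_P$ for its Weyl group. All standard parahorics are stable under $\mu$.

Let $\cL$ be the v-stack of $\mu$-equivariant pairs $(\cE, g)$ on the punctured formal disc at $z'$ such that $a = \chi(g)$ has no pole. Let $\cL_P$ classify in addition a reduction to $P$ which is stable under $g$ and $\mu$. The projection $p_P: \cL_\Iw \to \cL_P$ is proper.

The \'etale group scheme $\Gamma = \underline{\rm Hom}(\mu, J)$ over $\fc$ acts on $\cL$: a point above $a(z)$ lifts uniquely to the formal disc, and we multiply the action of $\mu$ by it. It also acts on each $\cL_P$. Indeed, at a geometric point any $g \in P$ is $P$-conjugate into $\Iw$, and then $J_a(O')$ maps into $\Iw$ by (J). By the {\em regular locus} we mean the locus where $a(z)$ is strongly regular.

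\begin{lemma} \label{small_lem}
The complex $p_{P*}\Lambda$ on $[\cL_P/\Gamma]$ has no self-extensions in negative degrees. Restriction to the regular locus is bijective on its endomorphisms.
\end{lemma}

\begin{proof}
The map $p_P$ is pulled back from the map of fixed point stacks
$$
[B_P/B_P]^\mu \longrightarrow [L_P/L_P]^\mu,
$$
where $B_P$ is the Borel subgroup of $L_P$. Since $\mu$ acts trivially on $T$, it acts on $L_P$ by inner automorphisms. So the target is a disjoint union of stacks $[L/L]$, with $L \subset L_P$ reductive of maximal rank. Over $[L/L]$, the map is a disjoint union of Grothendieck--Springer maps for $L^\circ$. These are small. Up to shift, the direct image is therefore the intermediate extension of a local system on the regular locus.

Both assertions thus hold on $[L_P/L_P]^\mu$, and also after any \'etale base change of $\fc$. They survive analytification \cite[\S27]{S17}. The map $\cL_P \to [L_P/L_P]^\mu$ is a composite of a torsor and a gerbe under pro-unipotent groups, so pullback along it is fully faithful (\cite[VI.4.1]{FS} and its proof). We conclude by descent along the \'etale groupoid defined by $\Gamma$.
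\end{proof}

On the regular locus, the Iwahori reductions stable under $g$ form a torsor under $\tW$, compatibly with $\Gamma$. We normalize the action so that the translation $t^\nu$ modifies a reduction by $\nu(\varpi')$. By Lemma \ref{small_lem}, the resulting action of $W_P$ on $p_{P*}\Lambda$ extends uniquely from the regular locus.

These actions fit together as follows. Let $\mathcal C$ be the category of standard parahorics, in which a morphism $P \to P'$ is an element $w\omega$ with $w \in W_{P'}$, $\omega \in \Omega$ and ${}^\omega P \subset P'$. Its classifying space is that of $\tW$, because the Coxeter complex is contractible. A morphism gives a proper map $\cL_P \to \cL_{P'}$ over $\cL$, and an isomorphism from the direct image of $p_{P*}\Lambda$ to $p_{P'*}\Lambda$. These are compatible with composition, as one checks on the regular locus. All higher compatibilities are automatic, since by the lemma the mapping spaces involved are discrete.

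We do this at all of $z_0, \dots, z_t$, and use boldface for products over these points. Let $\cM_P$ be obtained from $\cM$ by replacing the lattice at each $z'_i$, and at its translates under $\delta$, by a reduction to $P_i$ (Beauville--Laszlo gluing). The map $\cM_P \to \prod \cL_{P_i}$ is equivariant for the homomorphisms $\kappa_i: \cP \to \Gamma_i$, and its formation is cartesian in $P$.

Pull back $\boxtimes\, p_{P_i*}\Lambda$ to $\cM_P$, tensor with $\cS_V$, and push forward to $\cB$. The result is $h_{\Iw !}\cS_V$ for every $P$, where $h_\Iw$ is the Hitchin map with Iwahori level at all $z_i$. Hence $h_{\Iw !}\cS_V$ is a module over $\Lambda[\mathbf{\tW}]$ in the $\infty$-category of $\cP$-equivariant complexes on $\cB$. This category is defined by descent along the nerve of $\cP$. The $\mathbf W$-invariants of the module are $h_!\cS_V$, because centralizers of semisimple elements of $G$ are connected.

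Let $R = \Lambda[X_*]^W$, with its augmentation $R \to \Lambda$. Let $M = \Lambda \otimes_R \Lambda[X_*]$, regarded as a right $\tW$-module.

\begin{defn}
The {\em stable quotient} is the $\cP$-equivariant complex
$$
\cK_V = \bigoplus_{k \in \Z/n} \cK^k_V = \mathbf M \otimes^L_{\Lambda[\mathbf{\tW}]} h_{\Iw !}\cS_V.
$$
\end{defn}

There is a natural map $h_!\cS_V \to \cK_V$. The construction commutes with base change on $\cB$, and it is functorial in the sheaf on the local Hecke stack.

The next lemma says that the orbifold structure does not enlarge the stable quotient. Put $R' = \Lambda[eX_*]^W$. Let $\mathbf R$ and $\mathbf R'$ be the tensor products of the rings $R$ and $R'$ over all the $z_i$.

\begin{lemma} \label{induced_lem}
Let $H$ be a cohomology group of $\cS_V$ with compact support on a fiber of $\cM^k \to \cB$, or a direct image sheaf with compact support on $U$. Let $H_\Iw$ be the same with Iwahori level. Let $H' \subset H$ be the summand coming from the substack on which all $\mu_i$ act trivially on the fibers. Then $\mathbf R'$ preserves $H'$, and
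$$
\Tor_j^{\Lambda[\mathbf{\tW}]}(\mathbf M, H_\Iw) = \Tor_j^{\mathbf R}(\Lambda, H) = \Tor_j^{\mathbf R'}(\Lambda, H').
$$
These groups vanish for $j > (t+1)\dim T$.
\end{lemma}

\begin{proof}
We give the argument for one point; for several, take products. The action of $\mu$ on the fiber defines a locally constant map $\cL_\Iw \to {\rm Hom}(\mu, T) = X_*/eX_*$. This decomposes $H_\Iw$ as a direct sum. The group $\tW$ permutes the summands through its affine action on $X_*/eX_*$: this is clear on the regular locus, so it holds everywhere by Lemma \ref{small_lem}. Hence $H_\Iw$ is induced from the summand indexed by $0$, which is a module over $eX_* \rtimes W$. The $W$-invariants of that summand are $H'$.

The $W$-torus ${\rm Spec}\,\Lambda[X_*]$ has $1$ as its only point above the augmentation of $R$. Since $\ell \nmid |W|$, Chevalley's theorem shows that $R$ is regular at the augmentation and that $\Lambda[X_*]$ is flat over it there. So $M = \Lambda \otimes^L_R \Lambda[X_*]$. Moreover $\Lambda[X_*]$ is a projective $\tW$-module, and tensoring with it takes $W$-invariants. This gives the first equality and the vanishing.

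Since $\ell \nmid e$, the inclusion $\Lambda[eX_*] \subset \Lambda[X_*]$ is an isomorphism on completions at $1$. Therefore also $M = \Lambda \otimes^L_{R'} \Lambda[eX_*]$. Shapiro's lemma gives the second equality.
\end{proof}

Now let $a$ be a geometric point of $\cB$, and take the local rings $O \subset O'$ over its residue field. Let $\lambda: \mathbb G_m \to J_a$ be a homomorphism over $O$. Denote by $[\lambda]$ the operation which moves the lattice at $z'$ by $\lambda(\varpi')$. It is the twist by a point of $\cP^0$, namely the trivial torsor reglued by $\lambda(\varpi')$. Hence it commutes with $\mathbf{\tW}$. The following is a variant of a result of Yun \cite{Y14}.

\begin{lemma} \label{yun_lem}
The fiber of $h_\Iw$ at $a$ is a disjoint union of open pieces, indexed by the elements $\nu$ of one $W$-orbit in $X_*$. On the cohomology of the piece indexed by $\nu$, the operator $[\lambda]$ equals $t^\nu$. In particular $\prod_\nu ([\lambda] - t^\nu) = 0$.
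\end{lemma}

\begin{proof}
By (J), $\lambda$ preserves the Iwahori reduction. Projecting to $T$ gives a cocharacter $\nu$, which is locally constant. Its $W$-orbit is constant, since the fibers of $\chi$ are connected. Let $\bar g$ be the image of $g$ in $T$. By (J) again, a root $\alpha$ with $\langle \alpha, \nu \rangle \neq 0$ satisfies $\alpha(\bar g) \neq 1$.

Let $s$ be a simple affine reflection whose vector part $\alpha$ satisfies $\langle \alpha, \nu \rangle \neq 0$, and let $P$ be the corresponding parahoric. The image of $g$ in $L_P$ is then regular semisimple, so it lies in exactly two Borel subgroups. Both are $\mu$-stable, because one of them is. Over this locus $p_P$ is an \'etale double cover. There $s$ acts by the deck transformation, because it does so on the regular locus.

At a geometric point, choose a maximal torus of the Iwahori group scheme which contains the image of $\lambda$. The image of $g$ in $L_P$ commutes with the noncentral cocharacter $\lambda$, so it lies in this torus. Hence the deck transformation moves our alcove to the adjacent one in the apartment of this torus.

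A minimal gallery from an alcove to its translate by $\lambda$ crosses only walls whose roots do not vanish on $\lambda$. The preceding discussion therefore applies to each reflection in a reduced expression for $t^\nu$. The remaining factor lies in $\Omega$ and acts by an automorphism of $\cL_\Iw$. So on our piece $t^\nu$ is induced by a morphism over $\cL$ which agrees with $[\lambda]$ on geometric points. As $\cL_\Iw \to \cL$ is separated, the two morphisms are equal.
\end{proof}

\section{Unipotence of the Picard action} \label{unip_sec}

\begin{prop} \label{unip_prop}
There is an integer $d$ with the following property. For each geometric point $a$ of $\cB$ and each point $\xi$ of $\cP^0$ above it, $(\xi - 1)^d$ annihilates the cohomology of $(\cK_V)_a$.
\end{prop}

\begin{proof}
We may enlarge the field $C$ over which $a$ is defined, and in particular assume that it is large. By Proposition \ref{local_prop} and the commutativity of $\cP$, it suffices to treat $\cK_V^0$. Put $H = H^q_c(\cM^0_a, \cS_V)$. We will show that
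\begin{equation} \label{ell_eq}
\xi^\ell = 1 \quad \text{on } \Tor^{\mathbf R}_*(\Lambda, H).
\end{equation}
By Lemma \ref{induced_lem} and the hyper-Tor spectral sequence, we may then take $d = \ell\,((t+1)\dim T + 1)$.

Write the generic fiber of $J^\circ_a$ as $A \times J_u$, with $A$ a torus and $J_u$ a vector group. Call a closed point $v$ of $X_C$ {\em good} if it avoids $D$ and the $z_i$, the torus $A$ splits over $K_v$, and the cocharacters of $A$ extend to homomorphisms $\mathbb G_m \to J_a$ over $O_v$. Almost all points are good.

\smallskip
\noindent {\bf Step 1.} {\em On $H$, the operator $\xi$ is a product of operators $[\lambda]$, each taken at a good point or at one of the $z_i$.}

The group scheme $J_a^\circ$ is affine over $X_C \smallsetminus D$. Extend it to a smooth affine group scheme $\mathcal J$ over $X_C$. The trivialization near $D$ extends $\xi$ to an equivariant $\mathcal J$-torsor on $X'_C$. This torsor is algebraic, by GAGA for vector bundles \cite[II.2.7]{FS} and the Tannakian description of torsors.

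Since $k = 0$, the homomorphism $\kappa_i$ takes values in the maximal torus of the fiber of $J_a^\circ$ at $z_i$. It is therefore the restriction of a cocharacter of that torus. By smoothness, the cocharacter lifts to the completed local ring. After dividing $\xi$ by operators $[\lambda]$ at the $z_i$, we may thus assume that all $\kappa_i$ are trivial. The torsor then descends to $X_C$.

By Corollary \ref{tsen_cor} it is generically trivial. So it is given by an adele $(j_v)$ of $A \times J_u$, and $\xi$ is the product of the commuting operations which move the lattice at $v$ by $j_v$. Each of these acts on the pair $(\cM_a^0, \cS_V)$, also when $v \in D$. If $v \notin D$ and $j_v \in J_a(O_v)$, the operation is trivial.

Suppose $j_v = \exp(y)$, where $y$ is either sufficiently small or in ${\rm Lie}\, J_u(K_v)$. Let $c$ be the coordinate on the closed perfectoid unit disc. The family $\exp([c]y)$ joins $j_v$ to $1$, so $j_v$ acts trivially on $H$ by (H). By weak approximation we may assume that $j_v$ has this form at every point which is not good. At a good point, $j_v$ lies in $\lambda(\varpi_v)A(O_v)J_u(K_v)$ for some $\lambda$. This proves Step 1.

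\smallskip
\noindent {\bf Step 2.} {\em Each of these operators satisfies $([\lambda] - 1)^{|W|} = 0$ on $\Tor^{\mathbf R}_*(\Lambda, H)$.}

The polynomial $\prod_\nu (x - t^\nu)$ of Lemma \ref{yun_lem} has coefficients in $R$. Its image under the augmentation is a power of $x - 1$, of degree at most $|W|$. Since $\mathbf R$ acts on the Tor groups through its augmentation, this settles the operators at the $z_i$.

For a good point $v$, carry out \S\ref{springer_sec} at $v$ with $e = 1$. This gives one more action of $R$ on $H$, and Lemma \ref{yun_lem} holds for it. We claim that it coincides with the action at $z_0$. The construction can be made over $O = B^+_{\rm dR}(\Cp)$. It therefore varies in a family over $\Spd \Cp \times \Spd C$, with the points above $D$ and the branch points removed. This space is connected, by (P) and the first sentence of the proof of Lemma \ref{conn_lem}. It has points above both $v$ and $z_0$. So the claim follows from (H), and we conclude as before.

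\smallskip
As $\ell > |W|$, Step 2 gives $[\lambda]^\ell = 1$. The operators $[\lambda]$ commute with each other, so Step 1 gives (\ref{ell_eq}).
\end{proof}

\section{Comparison of excursion operators} \label{comp_sec}

Let $s$ be the cohomological dimension of $\pr_!$, and let $\overline\cK_V$ be the truncation of $\cK_V$ to degrees $[-s, 0]$. The truncation does not change the cohomology sheaf of $\pr_!\cK_V$ in degree $0$.

\begin{theorem} \label{iso_thm}
There is a canonical isomorphism $\iota: \overline\cK{}^0_V \to \overline\cK{}^1_V$. It commutes with base change on $\cB$ and with maps of Satake sheaves defined after such a base change. At each geometric point, its effect on cohomology is that of some point of $\cP^1$.
\end{theorem}

\begin{proof}
For $S \to \cB$, let $\mathcal D(S)$ be the $\infty$-category of $\cP$-equivariant complexes on $S$. It satisfies v-descent. By Proposition \ref{local_prop}, we can v-locally choose a section $\xi \in \cP^1(S)$. Because $\cP$ is commutative, $\xi$ defines an automorphism of the identity functor of $\mathcal D(S)$.

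We have $\xi^n \in \cP^0(S)$. By Proposition \ref{unip_prop}, $(\xi^n - 1)^d$ kills the cohomology sheaves of the bounded complex $\overline\cK_V|_S$. So $\xi^n - 1$ is a nilpotent endomorphism of this complex. As $\ell \nmid n$, we obtain a decomposition
\begin{equation} \label{split_eq}
\overline\cK_V|_S = \cK' \oplus \cK''
\end{equation}
in $\mathcal D(S)$, with $\xi - 1$ nilpotent on $\cK'$ and invertible on $\cK''$.

Since $\xi$ is natural, the complexes of morphisms between $\cK'$ and $\cK''$ vanish in both directions. This remains so after base change. A decomposition with these properties is therefore unique up to a contractible space of choices. Any other choice of $\xi$ differs from the first by a commuting unipotent operator, so it leads to the same decomposition. Hence (\ref{split_eq}) descends to $\cB$. For the same reason, it is respected by every equivariant map between complexes of this kind.

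We claim that each composite $\overline\cK{}^k_V \to \overline\cK_V \to \cK'$ is an isomorphism of ordinary complexes. This can be checked on the cohomology at a geometric point. There $\xi^n$ has order dividing $\ell^d$. Choose $c$ with $cn \equiv 1 \pmod{\ell^d}$, and put $\xi_1 = \xi^{1 - cn} \in \cP^1$. Then $\xi_1^n = 1$ on cohomology, and $\xi_1$ permutes the $n$ summands cyclically. The projection to $\cK'$ is $n^{-1}\sum_{i=0}^{n-1} \xi_1^i$, and the claim follows.

Define $\iota$ as the composite $\overline\cK{}^0_V \cong \cK' \cong \overline\cK{}^1_V$. On the cohomology at our point, it is $\xi_1$.
\end{proof}

Using $\iota$, we identify the degree zero cohomology sheaves of $\pr_!\cK_V^0$ and $\pr_!\cK_V^1$, and call the result $\cG_V$. The inclusions $\cM^F|_U \subset \cM^0$ and $\cM^E|_U \subset \cM^1$ give maps of sheaves on $U$
\begin{equation} \label{roof_eq}
\cH^{0,F}_V \longrightarrow \cG_V \longleftarrow \cH^{0,E}_V.
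\end{equation}

\begin{lemma} \label{cont_lem}
A section of $\cG_V$ over $\widetilde U$ which vanishes at one geometric point is zero.
\end{lemma}

\begin{proof}
By Lemma \ref{induced_lem}, the cohomology of $\pr_!\cK^0_V$ is the abutment of a spectral sequence with finitely many columns and terms $\Tor_j^{\mathbf R'}(\Lambda, \cH_V^{q,F})$. By Proposition \ref{exc_prop}(a), Lemma \ref{conn_lem} and (H), all its terms and differentials are constant on $\widetilde U$. So $\cG_V|_{\widetilde U}$ has a finite filtration with constant quotients. The lemma follows by induction on the length of the filtration.
\end{proof}

Choose a $C_0$-point $x$ of $\Spd \Cp$ whose divisor avoids the $z_i$. Choose $u \in U(C_0)$ above the image of $(x, \dots, x)$ in $(\Div^1_E)^I$. For $V = 1$, the stalk of (\ref{roof_eq}) at $u$ is a diagram $H^F \to \cG_{1,u} \leftarrow H^E$.

\begin{lemma} \label{SO_lem}
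Let $f$ and $\phi$ be $\Lambda$-valued.
\begin{enumerate}
\item[(a)] If $[f]$ and $[\phi]$ have the same image in $\cG_{1,u}$, then $f$ and $\phi$ are associated.
\item[(b)] The converse holds if $f$ and $\phi$ are supported above the elliptic locus of $\fc(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the support of $\cS_1$ the invariant $a$ has no poles. So above $u$, the complex $\cK_1$ is supported on the locally profinite set $\fc(F)$. Thus $\cG_{1,u} = \Gamma_c(\fc(F), \cH^0\cK^0_1)$, and an element of this group is determined by its stalks.

Let $a$ be strongly regular, and let $\mathcal Y^k$ be the support of $\cS_1$ in $\cM^k_a$. As $a$ is represented in $G(F)$ \cite{Ko}, the stack $\mathcal Y^0$ classifies equivariant $T_a$-bundles on $X'$. It is a disjoint union of translates of $\Bun_{T_a}$, hence of classifying stacks of $T_a(F)$. Twisting by a point of $\cP^1$ shows that $\mathcal Y^1$ has the same form. Consequently
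$$
H^0(\cK^k_1)_a = \Lambda \otimes_{\mathbf R} H^0_c(\mathcal Y^k).
$$
By Lemma \ref{yun_lem}, each factor $R$ of $\mathbf R$ acts through the inclusion $R \subset \Lambda[X_*(T_a)]$ and the operators $[\lambda]$. Twisting by a point of $\cP$ induces the identity on the automorphism groups $T_a(F)$, so it preserves $\int$. Hence $\int$ descends to $H^0(\cK^k_1)_a$. By the last assertion of Theorem \ref{iso_thm}, it is preserved by $\iota$. Now (a) follows from Proposition \ref{exc_prop}(c).

In (b), both classes have zero stalks outside the elliptic locus. So it suffices to show that for elliptic $a$ the nonzero functional $\int$ is injective on $H^0(\cK_1^0)_a$. The set $\pi_0\Bun_{T_a}$ is the group $B(T_a)$ of Galois coinvariants of $X_*(T_a)$. By Lemma \ref{induced_lem}, and because $e = 1$ at $z_0$, our stalk is a quotient of $\Lambda \otimes_R \Lambda[B(T_a)]$.

This is a local Artin ring. Its cotangent space is the space of Galois coinvariants of $(X_*(T_a) \otimes \Lambda)/(X_*(T_a) \otimes \Lambda)^W$. That space is zero, because $a$ is elliptic and the Galois group acts through a quotient of order prime to $\ell$. So the ring is $\Lambda$.
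\end{proof}

\begin{prop} \label{modl_prop}
Let $f$ and $\phi$ be associated $\Lambda$-valued functions supported above the elliptic locus. Let $Z$ be given by an excursion datum. Then $b(Z) * f$ and $Z * \phi$ are associated.
\end{prop}

\begin{proof}
By Lemma \ref{SO_lem}(b), $[f]$ and $[\phi]$ have the same image in $\cG_{1,u}$. Hence $\alpha[f]$ and $\alpha[\phi]$ have the same image in $\cG_{V,u}$.

Extend $\alpha[f]$ and $\alpha[\phi]$ from the point $(u, (x, \dots, x))$ to constant sections of $\cH_V^{0,F}$ and $\cH_V^{0,E}$ over $\widetilde U$. By Lemma \ref{cont_lem}, these two sections have the same image in $\cG_V$.

The group $W_E^I$ acts on $\widetilde U$ over $U$. Evaluating a constant section at the translates of the base point gives the action of $W_E^I$ on the stalk at $u$, for $F$ as well as for $E$. So $\gamma\alpha[f]$ and $\gamma\alpha[\phi]$ have the same image in $\cG_{V,u}$. Now apply $\beta$, Proposition \ref{exc_prop}(b) and Lemma \ref{SO_lem}(a).
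\end{proof}

\begin{cor} \label{char0_cor}
Proposition \ref{modl_prop} also holds with complex coefficients.
\end{cor}

\begin{proof}
Suppose that $c = \SO^\theta_a(Z * \phi) - \SO_a(b(Z) * f)$ is nonzero for some $a$. Choose a finitely generated subring of $\mathbb C$ over which the excursion datum is defined, and which contains $p^{\pm 1/2}$, $c^{\pm 1}$ and the values of $f$ and $\phi$. For almost all $\ell$, some isomorphism $\mathbb C \cong \overline{\mathbb Q}_\ell$ carries this ring into $\overline\Z_\ell$.

By \cite[Theorem 1.2]{S25}, this isomorphism carries $Z$ and $b(Z)$ to the $\ell$-adic excursion operators. These are defined over $\overline\Z_\ell$ and reduce to the excursion operators over $\Lambda$. By Proposition \ref{modl_prop}, the unit $c$ reduces to zero. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main_thm}} \label{proof_sec}

Now let $G$ be any quasi-split group. A {\em virtual character} will mean a finite complex linear combination of irreducible tempered characters. We call it {\em isotypic} if its constituents have a common parameter. We use the following known results. In them, $G$ is viewed as the principal endoscopic group of $({\rm Res}_{E/F}G, \theta)$, with transfer factor $1$.
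\begin{enumerate}
\item[(1)] Every $\phi$ is associated with some $f$ \cite[\S3.3]{La99}.
\item[(2)] Every stable virtual character is a sum of characters induced from stable elliptic virtual characters of standard Levi subgroups. A function killed by all stable virtual characters has vanishing stable orbital integrals \cite{Ar}.
\item[(3)] If $\Theta$ is stable and elliptic, there is a finite linear combination $\widetilde\Theta$ of twisted elliptic tempered characters such that $\widetilde\Theta(\phi) = \Theta(f)$ for all associated pairs. A combination of twisted elliptic characters which vanishes above the elliptic locus is zero \cite[Ch.~XI]{MW}.
\item[(4)] Convolution by $\Zst(G/F)$ preserves the functions with vanishing stable orbital integrals \cite{Han}. Hence the isotypic components of a stable virtual character are stable.
\end{enumerate}
The transfer $\Theta \mapsto \widetilde\Theta$ commutes with parabolic induction, so by (2) it is defined for all stable virtual characters. By the Weyl integration formulas, $\widetilde\Theta$ is the function $\Theta \circ \mathcal N$, up to a positive constant. The map $\pi \mapsto \varphi_\pi$ is compatible with parabolic induction, with twists by characters, and with maps inducing isomorphisms on adjoint groups \cite[I.9.6]{FS}. In particular each elliptic character, twisted or not, is isotypic, since its constituents lie in a single induced representation.

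\subsection{Proof of (B)}
Assume first that $G_{\rm der}$ is simply connected. The same then holds for all Levi subgroups. By (2) and (4) we may assume that $\Theta$ is elliptic. Write $\widetilde\Theta = \sum_\psi \widetilde\Theta_\psi$, grouping the twisted elliptic characters by their parameters $\psi$.

Let $\phi$ be supported above the elliptic locus. Choose an associated $f$. After multiplying $f$ by the characteristic function of the preimage of a compact open subset of $\fc(F)$, we may assume that it too is supported above the elliptic locus. For every excursion datum, Corollary \ref{char0_cor} gives
$$
\sum_\psi Z(\psi)\,\widetilde\Theta_\psi(\phi) = \widetilde\Theta(Z * \phi) = \Theta(b(Z) * f) = Z(\varphi|_{W_E}) \sum_\psi \widetilde\Theta_\psi(\phi).
$$
By (3) and the linear independence of twisted characters, $Z(\psi) = Z(\varphi|_{W_E})$ whenever $\widetilde\Theta_\psi \neq 0$. The functions $Z$ separate parameters, so $\psi = \varphi|_{W_E}$.

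In general, choose a $z$-extension $G_1 \to G$, with kernel an induced torus $Z_1$. It is surjective on points over $F$ and over $E$. The inflation of $\Theta$ is stable, and its composite with the norm is the inflation of $\Theta \circ \mathcal N$. By the case already treated, each $\psi$ with $\widetilde\Theta_\psi \neq 0$ is conjugate to $\varphi|_{W_E}$ under $\widehat G_1$.

The image of the conjugating element in $\widehat Z_1$ is fixed by $W_E$. As $Z_1$ is induced, the group $\widehat Z_1^{W_E}$ is connected. It is therefore the image of $Z(\widehat G_1)^{W_E}$. So the two parameters are already conjugate under $\widehat G$. \qed

\subsection{Proof of (A)}
Let $\phi$ and $f$ be associated. By (1), choose $f'$ associated with $Z * \phi$. For every stable isotypic $\Theta$, with parameter $\varphi$, part (B) gives
$$
\Theta(f') = \widetilde\Theta(Z * \phi) = Z(\varphi|_{W_E})\,\widetilde\Theta(\phi) = b(Z)(\varphi)\,\Theta(f) = \Theta(b(Z) * f).
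$$
By (2) and (4), the functions $f'$ and $b(Z) * f$ have the same stable orbital integrals. \qed

\subsection{Proof of (C)}
The group ${\rm Gal}(L/F)$ is solvable, so we may assume that $L = E$ is cyclic over $F$. Passing to the supercuspidal support and twisting by an unramified character, we may assume that $\pi$ is unitary and supercuspidal.

Let $\Theta$ be the orthogonal projection of the character of $\pi$ to the stable subspace of the elliptic virtual characters with the same central character. On the elliptic set, $\Theta$ is obtained by averaging over stable classes \cite{Ar}. Elliptic characters with different parameters are orthogonal. So (4) shows that $\Theta$ is isotypic, with parameter $\varphi_\pi$.

The local expansion of the character of $\pi$ at the identity has a nonzero constant term, proportional to the formal degree \cite{HC}. Its other terms are homogeneous of negative degree. Averaging preserves the constant term, so $\Theta$ does not vanish identically on any neighborhood of the identity (compare \cite{Han}). Elements near the identity are $r$-th powers, and hence norms. Thus $\Theta \circ \mathcal N \neq 0$. By (B), any representation $\Pi$ occurring in it has $\varphi_\Pi = \varphi_\pi|_{W_E}$. \qed

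\begin{thebibliography}{HKW}

\bibitem[Ar]{Ar} J.~Arthur, {\em On local character relations}, Selecta Math. (N.S.) {\bf 2} (1996).

\bibitem[AC]{AC} J.~Arthur, L.~Clozel, {\em Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies {\bf 120}, 1989.

\bibitem[Ba]{Ba} S.~Bartling, {\em Sur la cohomologie \'etale de la courbe de Fargues--Fontaine}, preprint, 2022.

\bibitem[BKV]{BKV} A.~Bouthier, D.~Kazhdan, Y.~Varshavsky, {\em Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, Adv. Math. {\bf 408} (2022).

\bibitem[Chi]{Chi} J.~Chi, {\em Geometry of Kottwitz--Viehmann varieties}, J. Inst. Math. Jussieu {\bf 21} (2022).

\bibitem[Cl]{Cl} L.~Clozel, {\em The fundamental lemma for stable base change}, Duke Math. J. {\bf 61} (1990).

\bibitem[CF]{CF} S.~Cotner, T.~Feng, {\em Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

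\bibitem[Fa]{Fa} L.~Fargues, {\em $G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. {\bf 156} (2020).

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, {\em Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fe]{Fe} T.~Feng, {\em Modular functoriality in the local Langlands correspondence}, preprint, 2023.

\bibitem[FN]{FN} E.~Frenkel, B.~C.~Ng\^o, {\em Geometrization of trace formulas}, Bull. Math. Sci. {\bf 1} (2011).

\bibitem[GR]{GR} O.~Gabber, L.~Ramero, {\em Almost ring theory}, Lecture Notes in Math. {\bf 1800}, 2003.

\bibitem[GWZ]{GWZ} M.~Groechenig, D.~Wyss, P.~Ziegler, {\em Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. {\bf 221} (2020).

\bibitem[GHW]{GHW} D.~Gulotta, D.~Hansen, J.~Weinstein, {\em An enhanced six-functor formalism for diamonds and v-stacks}, preprint, 2022.

\bibitem[H09]{H09} T.~Haines, {\em The base change fundamental lemma for central elements in parahoric Hecke algebras}, Duke Math. J. {\bf 149} (2009).

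\bibitem[H12]{H12} T.~Haines, {\em Base change for Bernstein centers of depth zero principal series blocks}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012).

\bibitem[H14]{H14} T.~Haines, {\em The stable Bernstein center and test functions for Shimura varieties}, arXiv:1304.6293.

\bibitem[H15]{H15} T.~Haines, {\em On Satake parameters for representations with parahoric fixed vectors}, Int. Math. Res. Not. (2015).

\bibitem[Han]{Han} D.~Hansen, {\em Excursion operators and the stable Bernstein center}, preprint, 2026.

\bibitem[HKW]{HKW} D.~Hansen, T.~Kaletha, J.~Weinstein, {\em On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi {\bf 10} (2022).

\bibitem[HC]{HC} Harish-Chandra, {\em Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. {\bf 16}, Amer. Math. Soc., 1999.

\bibitem[HM]{HM} C.~Heyer, L.~Mann, {\em 6-functor formalisms and smooth representations}, preprint, 2024.

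\bibitem[Ko]{Ko} R.~Kottwitz, {\em Rational conjugacy classes in reductive groups}, Duke Math. J. {\bf 49} (1982).

\bibitem[La90]{La90} J.-P.~Labesse, {\em Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. {\bf 61} (1990).

\bibitem[La99]{La99} J.-P.~Labesse, {\em Cohomologie, stabilisation et changement de base}, Ast\'erisque {\bf 257} (1999).

\bibitem[LiQ]{LiQ} Q.~Li, {\em Compatibility of semisimple local Langlands parameters with parahoric Satake parameters}, Manuscripta Math. {\bf 172} (2023).

\bibitem[LiS]{LiS} S.~Li, {\em Base change fundamental lemma for Bernstein centers of principal series blocks}, arXiv:2602.12336.

\bibitem[Lu]{Lu} G.~Lusztig, {\em Affine Weyl groups and conjugacy classes in Weyl groups}, Transform. Groups {\bf 1} (1996).

\bibitem[MW]{MW} C.~M{\oe}glin, J.-L.~Waldspurger, {\em Stabilisation de la formule des traces tordue}, Progr. Math. {\bf 316}, {\bf 317}, 2016.

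\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o, {\em Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES {\bf 111} (2010).

\bibitem[S17]{S17} P.~Scholze, {\em \'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[S25]{S25} P.~Scholze, {\em Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

\bibitem[Y11]{Y11} Z.~Yun, {\em Global Springer theory}, Adv. Math. {\bf 228} (2011).

\bibitem[Y14]{Y14} Z.~Yun, {\em The spherical part of the local and global Springer actions}, Math. Ann. {\bf 359} (2014).

\end{thebibliography}

\end{document}
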